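\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem*{condS}{Condition S}
\newtheorem*{condG}{Condition G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\tP}{\mathtt P}
\newcommand{\tE}{\mathtt E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\title{Quenched invariance principle for the deterministic billiard\\ in a rough random tube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
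\maketitle

\begin{abstract}
We study a point particle in an infinite planar tube whose walls are a smooth periodic profile plus an arbitrarily small random roughness of class $C^{1,\beta}$. The walls are sampled once, and the particle is reflected specularly, so its motion is deterministic. For small $\beta$, and for gently sloped profiles along which the particle cannot glide forever, we prove that in almost every tube the rescaled horizontal position converges to a Brownian motion with positive nonrandom variance. The only randomness is in the initial condition, which may have any absolutely continuous law. We also prove Fick's law, with a transport diffusion coefficient equal to the self-diffusion coefficient. No hyperbolicity is used. On each time scale we couple the billiard with a stochastic billiard driven by the part of the roughness that the particle has not yet resolved.
\end{abstract}

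\section{Introduction}

In a sufficiently dilute gas, a molecule confined to a pore hardly ever meets another molecule, and its motion is governed by the wall. Real walls are rough. Since Knudsen, it has been customary to replace their fine geometry by a probabilistic rule: at each collision the molecule draws a new direction, using fresh randomness. The resulting stochastic billiard was studied by Comets, Popov, Sch\"utz and Vachkovskaia \cite{CPSV1}. They proved that in a stationary random tube it satisfies a quenched invariance principle \cite{CPSV2}, and that the diffusion coefficient of one molecule is also the coefficient in Fick's law \cite{CPSV3}. The influence of self-similar roughness on these two coefficients has been much discussed in the physics literature; see, for example, \cite{MC}.

The roughness of a solid is frozen, however. A molecule that comes back to the same place meets the same surface, and in a tube it comes back again and again. This leaves open the question that lies behind the stochastic model. Does a particle that obeys the laws of mechanics, in one fixed tube with rough walls, diffuse?

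The available results address other regimes. A microscopic structure can imitate a random reflection law in the limit where its size goes to zero \cite{ABS}, and it defines a Markov chain if the point of entry is resampled at each visit \cite{FY}. Invariance principles for fixed billiard tables are known for periodic dispersing billiards \cite{BS} and their local perturbations \cite{DSV}, and recurrence is known for random dispersing tubes \cite{CLS}. These results rest on uniform hyperbolicity. In random force fields and in the random Lorentz gas, Brownian motion has been derived in weak coupling or low density limits, up to times tied to the small parameter \cite{KR,LT}; see \cite{Det} for a survey. For channels without dispersing walls, simulations show normal or anomalous transport depending on the geometry \cite{SL}. We know of no earlier invariance principle for a specular billiard in a fixed random tube with nondispersing walls.

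In this paper we answer the question positively for a class of planar tubes with self-affine roughness. The tube is fixed, no noise is added, and the only limit taken is that of large time. We obtain the analogues of the main results of \cite{CPSV2} and \cite{CPSV3} for the mechanical system itself.

Let us describe the strategy. Split the roughness into a visible part, with wavelengths larger than $\delta$, and a hidden part. The slope of the hidden part is of order $\alpha=\delta^\beta$. For a time $\delta^{-c}$, the particle does not return within distance $\delta$ of a place where it has already touched the wall. During that time the hidden part can be resampled at every visit, and the billiard coincides with a stochastic billiard whose noise has strength $\alpha$. We show that this stochastic billiard is close to a Brownian motion, with some variance $\sigma_\delta^2\ge\alpha^{C}$, as soon as the time exceeds $\alpha^{-C}$. The exponents $c$ and $C$ are absolute. If $\beta$ is small, the windows of time $[\alpha^{-C},\delta^{-c}]$ that correspond to $\delta$ and to $\delta/2$ overlap. Both Brownian motions then approximate the same deterministic motion, so $\sigma_{\delta/2}/\sigma_\delta$ is very close to $1$. It follows that $\sigma_\delta$ has a positive limit.

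Several ingredients have a history. Coupling a mechanical motion with a Markov process until its first self-intersection goes back at least to \cite{KP}, and is central in \cite{KR,LT}. That irregular coefficients can act as noise is the theme of \cite{CG}. An iteration of homogenization over infinitely many scales is used, for a different purpose, in \cite{AV}. We also use the splitting technique of \cite{Num}, in a form that respects time reversal, and the two-particle argument of \cite{BSz} to pass from averaged to quenched statements.

In Section~\ref{s_results} we define the tube and state the results. In Section~\ref{s_stoch} we construct the stochastic billiards, couple them with the deterministic one, and reduce each of them to a reversible random walk on $\Z$. The main results are proved in Section~\ref{s_proofs}. In the Appendix we check our geometric condition for a sinusoidal tube.

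\section{Notation and results}\label{s_results}

Points of the plane are written $z=(x,y)$. Let $f_-<f_+$ be real-analytic functions of period $1$, and put $\bar w=\int_0^1(f_+-f_-)\,dx$. They describe the smooth profile of the tube, on which we impose two conditions.

\begin{condS}
We have $|f'_\pm|\le 1/10$.
\end{condS}

The second condition says that a particle cannot travel far by grazing collisions alone. A continuous piecewise linear function $y$ on an interval is called \emph{$\theta_0$-gliding} if $f_--\theta_0\le y\le f_++\theta_0$ and each of its breakpoints $x$ is of one of the following two types, $+$ or $-$. At a breakpoint of type $\pm$ we have $|y(x)-f_\pm(x)|\le\theta_0$, and both one-sided derivatives of $y$ are within $\theta_0$ of $f'_\pm(x)$. The slope of $y$ decreases at breakpoints of type $+$ and increases at those of type $-$.

\begin{condG}
There are $\theta_0,T_0>0$ such that no function on an interval of length $T_0$ is $\theta_0$-gliding.
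\end{condG}

In particular, the tube contains no straight line. Some condition of this kind is natural in the plane, where a straight corridor gives the Knudsen billiard an infinite second moment \cite[Proposition 2.2]{CPSV2}. Both conditions hold for the sinusoidal tube
\begin{equation}\label{cosine}
f_-(x)=a\cos 2\pi x,\qquad f_+=f_-+w,\qquad 0<w<a\le \frac1{20\pi}.
\end{equation}

We now add the roughness. Let $\psi$ be the quadratic B-spline, that is, the threefold convolution of the indicator of $[-1/2,1/2]$. It is of class $C^{1,1}$, it is supported in $[-3/2,3/2]$, and
\begin{equation}\label{spline}
\sum_{j\in\Z}\psi(u-j)=1,\qquad \sum_{j\in\Z}j\,\psi(u-j)=u .
\end{equation}
Under $\PP$, let $(\xi^\pm_{n,j})$ be independent and uniform on $[-1,1]$. For $\beta\in(0,1)$ and $\eps>0$ put
\begin{equation}\label{walls}
F_\pm(x)=f_\pm(x)+\eps\sum_{n\ge0}2^{-(1+\beta)n}\sum_{j\in\Z}\xi^\pm_{n,j}\,\psi(2^nx-j).
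\end{equation}
The $n$th \emph{level} of this series has wavelength $2^{-n}$ and slope of order $\eps2^{-\beta n}$. The walls $F_\pm$ are of class $C^{1,\beta}$. The random tube is $\omega=\{F_-(x)<y<F_+(x)\}$.

The particle moves in $\omega$ along straight lines at unit speed, and the angle of reflection equals the angle of incidence. This flow preserves the Liouville measure $dz\,d\phi$, where $\phi$ is the direction of motion, and it is defined for all times outside a null set. The classical proof \cite[Chapter 6]{CFS} applies to $C^1$ walls: tangential rays are negligible by Sard's theorem, and accumulation of collisions is negligible by Poincar\'e recurrence. Let $X_t$ be the abscissa of the particle at time $t$.

\begin{theo}\label{t_ip}
There is an absolute constant $\beta_0>0$ with the following property. Assume Conditions S and G, let $0<\beta\le\beta_0$, and let $\eps>0$ be small enough. Then there is a constant $\sigma\in(0,\infty)$ such that, for $\PP$-almost every $\omega$ and for every absolutely continuous law of the initial position and direction, the process $(\sigma^{-1}s^{-1/2}X_{st})_{t\ge0}$ converges in law to standard Brownian motion as $s\to\infty$.
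\end{theo}

Next, consider the piece of the tube between $x=0$ and $x=L$. Put a reservoir of ideal gas with unit density on its left, and a vacuum on its right. The stationary current is
\[
\cJ_L(\omega)=\frac1{2\pi}\int_{F_-(0)}^{F_+(0)}dy\int_{-\pi/2}^{\pi/2}d\phi\,\cos\phi\;
\mathbf 1\{\text{the orbit of $((0,y),\phi)$ reaches $x=L$ before it returns to $x=0$}\}.
\]

\begin{theo}\label{t_fick}
Under the assumptions of Theorem~\ref{t_ip}, $\PP$-almost surely,
\[
\lim_{L\to\infty}L\,\cJ_L(\omega)=\bar w\,\frac{\sigma^2}2 .
\]
\end{theo}

Thus the current equals the mean cross-section, times the density gradient $1/L$, times the self-diffusion coefficient $\sigma^2/2$.

\begin{rem}
(i) The amplitude $\eps$ may be arbitrarily small, but it cannot be expected to be zero. In the smooth tube \eqref{cosine}, the vertical periodic orbit at $x=0$ is linearly stable, and such orbits typically trap a set of positive measure.

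(ii) The constant $\sigma$ is obtained as the limit of the diffusion constants $\sigma_k$ of a sequence of stochastic billiards, and the convergence is exponentially fast in $k$.

(iii) We have not optimized $\beta_0$, and the value given by the proof is very small. Our results do not cover larger $\beta$, smooth random walls, or tubes in higher dimensions.
\end{rem}

\section{The stochastic billiards and their regeneration structure}\label{s_stoch}

\subsection{Chords and steps}

Call a pair of walls \emph{admissible} if it is within $\eps_0$ of $(f_-,f_+)$ in the $C^1$ norm. The statements of this subsection hold for all paths that are reflected specularly by admissible walls, even if the walls change between collisions.

Suppose that at all collisions in a piece of such a path, the angle with the tangent to the wall is smaller than $\theta$. If $\theta$ and $\eps_0$ are small, the piece is a segment or the graph of a $\theta_0$-gliding function with bounded slope. By Condition G, we can therefore fix $\theta\in(0,1/10)$ and $T_1$ so that every piece of duration $T_1$ contains a \emph{steep} collision, meaning one with angle at least $\theta$.

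A ray that starts at a point $(x,y)$ near a wall and points into the tube is \emph{transversal} if its angle with the tangent to $f_\pm$ at $x$ is at least $\theta/4$. The \emph{core} of the tube is the set $\{f_-+\ell<y<f_+-\ell\}$. We choose $\ell$ small, and then $\eps_0<\min(\ell/2,\theta/4,1/100)$ smaller still. This ensures that, along a transversal ray, the vertical distance to any admissible wall grows at a rate bounded below until the ray enters the core. We take $\eps\le1/2$ so small that all walls \eqref{walls} and all their partial sums are admissible.

Let $M$ be the set of directed chords of the core, and let $\lambda$ be the measure on $M$ induced by the usual invariant measure on directed lines. Let $\iota$ be the reversal of chords. A path runs through a sequence of chords $\zeta_0,\zeta_1,\dots$. Its $t$th \emph{step} consists of $\zeta_t$ and the excursion outside the core that follows it. The \emph{position} of a chord is the abscissa of its starting point, and $M_i(r)$ is the set of chords with position in $[i-r,i+r]$. A chord is \emph{upright} if its angle with the vertical is at most $1$. We use the following facts.
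\begin{itemize}
\item[(F1)] A collision whose two rays are transversal is the only collision in its step. This applies to every steep collision.
\item[(F2)] The duration of a step is bounded. There is $N_0$ such that any $N_0$ consecutive steps last at least $T_1$, and hence contain a steep collision.
\item[(F3)] A collision changes the angle with the vertical by less than $1/4$. It can reverse the horizontal velocity only if this angle is less than $1/4$. An upright chord lies on a flight from one wall to the other, and all rays at both ends of this flight are transversal.
\end{itemize}
Here (F1) follows from the choice of $\ell$, and (F3) from Condition S. For the second part of (F2), note that collisions in different steps are separated by a time bounded below. Moreover, by analyticity, a flight contains a bounded number of chords.

For fixed walls, the map $T:\zeta_0\mapsto\zeta_1$ preserves $\lambda$ and satisfies $\iota T\iota=T^{-1}$. The billiard flow is a suspension over it.

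For a transversal ray from $z$ in direction $\phi$, let $\zeta^+(z,\phi)$ be the first chord on the ray, and put $\zeta^-(z,\phi)=\iota\zeta^+(z,\phi)$. If $r$ is the arc length that locates $z$ on the line of the chord $\zeta=\zeta^\pm(z,\phi)$, then
\begin{equation}\label{lines}
dz\,d\phi=\lambda(d\zeta)\,dr .
\end{equation}

\subsection{The stochastic billiard of level $k$}

Fix a large integer $k$, and put
\[
\delta=2^{-k},\qquad\alpha=\delta^\beta .
\]
Write $F_\pm=F^0_\pm+g_\pm$. The \emph{visible} walls $F^0_\pm$ consist of $f_\pm$ and the levels $n<k$, and the \emph{hidden} part $g_\pm$ consists of the levels $n\ge k$. Then $|g_\pm|\le\delta\alpha$ and $|g'_\pm|\le C\alpha$.

\emph{Constants.} The letters $c,C$ denote positive constants that do not depend on $k$ or on the realization of the walls. They may depend on $f_\pm$, $\beta$, $\eps$ and the initial law. The letter $K$ denotes a quantity of the form $C\alpha^{-A}$, where \emph{the exponent $A$ is absolute}. All three may change from line to line.

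Given the visible walls, the \emph{stochastic billiard of level $k$} is the path that uses a new independent copy of $g$ in each step. We write $\tP^k,\tE^k$ for its law, and $\tP_\omega,\tE_\omega$ for the law of the deterministic billiard. Under $\tP^k$ the chords form a Markov chain, with kernel $P$. We write $\lambda P$ for the measure $\lambda(d\zeta)P(\zeta,d\zeta')$. Being an average over fixed walls, it has both marginals equal to $\lambda$, and it is \emph{reciprocal}: it is invariant under $(\zeta,\zeta')\mapsto(\iota\zeta',\iota\zeta)$. Until the end of Section~\ref{s_proof_ip}, the initial chord has a fixed law with bounded density and bounded support, unless we say otherwise.

For a small constant $c_1$, define the layers
\[
\cL_\pm=\{|y-F^0_\pm(x)|\le c_1\delta\alpha\},\qquad \cL=\cL_-\cup\cL_+ .
\]
Two transversal directions $\phi,\phi'$ at $z=(x,y)\in\cL$ are \emph{matched} if their bisector is within $c_1\alpha$ of the normal to the visible wall at $x$.

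\begin{lmm}\label{l_collision}
Restrict $\lambda P$ to the steps in which a collision with two transversal rays occurs. Then the collision point $z$ and the directions $\phi,\phi'$ of the two rays are distributed according to $W\,dz\,d\phi\,d\phi'$, and the two chords are $\zeta^-(z,\phi)$ and $\zeta^+(z,\phi')$. The density $W$ is at most $C\delta^{-1}\alpha^{-2}$, and it vanishes unless $z$ is within $\delta\alpha$ of the visible wall. If $c_1$ is small enough, then $W\ge c\delta^{-1}\alpha^{-2}$ whenever $z\in\cL$ and $\phi,\phi'$ are matched.
\end{lmm}

\begin{proof}
Fix $x$ and one of the walls. At most three coefficients of level $k$ contribute to the vector $(g(x)/\delta\alpha,\,g'(x)/\alpha)$. By \eqref{spline}, the choice $\xi_{k,j}=A_1+A_2(j-2^kx)$ contributes $\eps(A_1,A_2)$. So the linear map from these coefficients to the vector is bounded and has a bounded right inverse, uniformly in $x$ and $k$. The contribution of level $k$ therefore has a density that is bounded above, and bounded below near the origin.

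The finer levels are independent of level $k$. Their contribution is smaller than any given constant with probability bounded below, since it suffices that boundedly many coefficients be small. Hence the height $y$ of the wall at $x$ and the direction $\gamma$ of its normal have a joint density $q_x(y,\gamma)$ with the three properties claimed for $W$.

For a fixed wall, collisions are distributed according to $\cos(\phi-\gamma)\,d\phi\,ds$, where $ds$ is arc length, and $\phi'=2\gamma-\phi$. By (F1), each such collision corresponds to exactly one step. Average over $g$ and change variables from $\gamma$ to $\phi'$. This gives $W=q_x(y,\gamma)$ times a factor that is bounded above and below on transversal rays.
\end{proof}

By \eqref{lines}, given the incoming chord, the position $r$ of the collision on its line and the outgoing direction have law $W\,dr\,d\phi'$. On transversal rays, $r$ ranges over an interval of length at most $C\delta\alpha$.

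\subsection{Coupling with the deterministic billiard}

Define the \emph{boxes}
\[
B^\pm_j=\{j\delta\le x<(j+1)\delta,\ |y-F^0_\pm(x)|\le\delta\},\qquad j\in\Z .
\]
For fixed walls, the Liouville flux into a box is at most twice its perimeter. Hence, for every box $B$,
\begin{equation}\label{boxflux}
\int\tP^k[\text{step $0$ visits $B$}\mid\zeta_0=\zeta]\,\lambda(d\zeta)\le C\delta .
\end{equation}

\begin{lmm}\label{l_spread}
Let $U$ be the event that $\zeta_1$ is upright. For almost every $\zeta_0$, every box $B$ and every $t\ge1$,
\[
\tP^k[U,\ \text{step $t$ visits $B$}\mid\zeta_0]\le C\delta\alpha^{-2}.
\]
\end{lmm}

\begin{proof}
On $U$, steps $0$ and $1$ each contain one collision, at points $z_0$ and $z_1$ on opposite walls, and Lemma~\ref{l_collision} applies to both. Let $r_0,r_1$ locate these points on the incoming lines, and let $\phi_0,\phi_1$ be the outgoing directions. The density of $(r_0,\phi_0)$ is at most $C\delta^{-1}\alpha^{-2}$. Given $r_0$, step $1$ can visit $B$ only if $\phi_0$ lies in an interval of length $C\delta$. Integrating over $r_0$ gives the bound $C\delta/\alpha$ for $t=1$.

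The density of $(r_0,\phi_0,r_1,\phi_1)$ is at most $C\delta^{-2}\alpha^{-4}$. For fixed $r_0$, the pair $(\phi_0,r_1)$ gives polar coordinates of $z_1$ around $z_0$, and $|z_1-z_0|\ge c$. So $d\phi_0\,dr_1\le C\,dz_1$. By \eqref{lines}, $dz_1\,d\phi_1=\lambda(d\zeta_2)\,dr$. Both $r_0$ and $r$ range over intervals of length $C\delta\alpha$. It follows that, on $U$, the law of $\zeta_2$ is at most $C\alpha^{-2}\lambda$. Since $P$ preserves $\lambda$, the same holds for all later chords, and \eqref{boxflux} concludes the proof.
\end{proof}

\begin{lmm}\label{l_return}
Suppose that steps $i<j$ visit boxes of the same wall whose indices differ by at most $4$. Then $\zeta_{m+1}$ is upright for some $m$ with $i<m<j$.
\end{lmm}

\begin{proof}
Between the two visits the particle enters the core, so it travels for a time at least $c$. Its horizontal displacement is at most $5\delta$. If its angle with the vertical stayed above $1/4$, its horizontal velocity would keep its sign by (F3), and the displacement would be at least $c\sin(1/4)$. For large $k$ this is impossible. So some chord $\zeta_t$ with $i\le t\le j+1$ makes an angle at most $1/4$ with the vertical. By (F3), all chords with index within $2$ of $t$ are upright.

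If $j=i+1$, then $\zeta_{i+1}$ is upright, so steps $i$ and $j$ take place at opposite walls. This is a contradiction. Hence $j\ge i+2$, and we take for $m+1$ the point of $[i+2,j]$ closest to $t$.
\end{proof}

\begin{prop}\label{p_coupling}
Let $\Psi$ be a measurable function of the first $N$ steps of the path, with values in $[0,1]$. Then, for all visible walls,
\[
\bigl|\EE[\tE_\omega\Psi\mid F^0]-\tE^k\Psi\bigr|+\EE\bigl[(\tE_\omega\Psi-\tE^k\Psi)^2\mid F^0\bigr]\le CN^4\delta\alpha^{-2}.
\]
\end{prop}

\begin{proof}
Group the hidden coefficients of each wall into blocks: $\xi_{n,j'}$ belongs to block $j$ if $j'2^{-n}\in[j\delta,(j+1)\delta)$. The particle can meet the wall only inside a box, and the wall inside box $j$ depends only on the blocks $j-2,\dots,j+2$. We \emph{read} these blocks when the particle enters the box.

Run a path as follows. In each step, use the true values of the blocks that were not read in earlier steps, and new independent copies of the others. Given the past, the unread blocks have their original law. So this path is the stochastic billiard of level $k$. It coincides with the deterministic path as long as no block is read in two different steps.

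Let us estimate the probability of this failure. The path stays within distance $CN$ of the origin, where there are at most $CN/\delta$ boxes. Its chords have bounded densities, so by \eqref{boxflux} it visits on average at most $CN^2$ boxes. By Lemma~\ref{l_return}, failure requires indices $m<j\le N$ with two properties: $\zeta_{m+1}$ is upright, and step $j$ visits a box whose index is within $4$ of that of a box visited before step $m$. Condition on the path before step $m$, apply Lemma~\ref{l_spread}, and sum over $m$, $j$ and the boxes. The probability of failure is at most $CN^4\delta\alpha^{-2}$. This bounds the first term.

Now run a second path by the same rule, from an independent initial chord, after the first has finished. The two paths are independent stochastic billiards. By \eqref{boxflux}, the second reads a block already read by the first with probability at most $CN^3\delta$. Hence $\EE[(\tE_\omega\Psi)^2\mid F^0]$ is within $CN^4\delta\alpha^{-2}$ of $(\tE^k\Psi)^2$. Expanding the square bounds the second term.
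\end{proof}

\subsection{A Poincar\'e inequality}

From now on we must show that the stochastic billiard homogenizes at a cost that is polynomial in $\alpha$. Negative powers of $\delta$ are not allowed. Put
\[
\cE(u)=\int\bigl(u(\zeta')-u(\zeta)\bigr)^2\,\lambda P(d\zeta,d\zeta').
\]

\begin{lmm}\label{l_poincare}
Fix $r>0$. For every $u\in L^2(\lambda)$ there are numbers $\bar u_i$ such that
\[
\sum_{i\in\Z}\int_{M_i(r)}(u-\bar u_i)^2\,d\lambda\le K\,\cE(u).
\]
\end{lmm}

\begin{proof}
Fix $i$. All integrals below are restricted to a bounded distance from $i$, which does not depend on $k$ and may grow from one display to the previous one. Let $\cE_i$ be the corresponding part of $\cE(u)$. It suffices to bound the $i$th term by $K\cE_i$. Let $\varrho(dz)=dz/(\delta\alpha)$ on $\cL$.

\emph{Directions.} For $z\in\cL$, let $I_z$ be the interval of inward directions whose angle with the visible wall is at least $\theta/2$. Cut it into equal subintervals with length between $c_1\alpha/4$ and $c_1\alpha/2$. Each subinterval is matched to its mirror image and to the neighbours of that image. We chain these $O(1/\alpha)$ relations by the Cauchy--Schwarz inequality, and then apply the lower bound in Lemma~\ref{l_collision}. If $v(z)$ denotes the mean of $u(\zeta^+(z,\cdot))$ over $I_z$, we obtain
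\begin{equation}\label{P1}
\sum_\pm\int\varrho(dz)\int_{I_z}\bigl(u(\zeta^\pm(z,\phi))-v(z)\bigr)^2d\phi\le K\cE_i .
\end{equation}

\emph{Positions.} Let $z\in\cL_-$ and $z'\in\cL_+$ have abscissas within a small constant $c_2$ of each other. The segment from $z$ to $z'$ contains a single chord, which is upright. It is of the form $\zeta^+(z,\cdot)$ and also of the form $\zeta^-(z',\cdot)$. So we can compare both $v(z)$ and $v(z')$ with the value of $u$ on this chord. In polar coordinates around $z$, the image of $\varrho(dz')$ in the angle is at most $C\,d\phi$, and the same is true with $z$ and $z'$ exchanged. Hence \eqref{P1} gives
\[
\iint_{|x-x'|\le c_2}\bigl(v(z)-v(z')\bigr)^2\varrho(dz)\varrho(dz')\le K\cE_i .
\]
The projection of $\varrho$ on the $x$-axis is a constant multiple of Lebesgue measure. Chaining over boundedly many intervals of length $c_2/2$, we find $\bar u_i$ such that $\int(v-\bar u_i)^2d\varrho\le K\cE_i$.

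\emph{All chords.} Let $S$ be the set of chords whose step has a steep collision for some value of $g$. The line of such a chord crosses $\cL$ along a length at least $c\delta\alpha$, with reversed direction in $I_z$. By \eqref{lines} and the preceding bounds,
\[
\int_S(u-\bar u_i)^2d\lambda\le K\cE_i .
\]
Finally, by (F2), at least one of $\zeta_0,\dots,\zeta_{N_0}$ belongs to $S$. Therefore
\[
(u(\zeta_0)-\bar u_i)^2\le C\sum_{t<N_0}\bigl(u(\zeta_{t+1})-u(\zeta_t)\bigr)^2+C\sum_{t\le N_0}\bigl(u(\zeta_t)-\bar u_i\bigr)^2\mathbf 1_S(\zeta_t).
\]
Integrate over $\zeta_0\in M_i(r)$ and use the invariance of $\lambda$.
\end{proof}

\subsection{Stations and the reversible walk}

The chain $P$ is not reversible. We now find regeneration states that are fixed by time reversal.

\begin{lmm}\label{l_minor}
There are a nonrandom $\kappa\in[1/K,1]$ and probability measures $\nu_i\le K\lambda$, $i\in\Z$, carried by the upright chords of $M_i(C)$, such that
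\[
\lambda P^3\ge2\kappa\sum_{i\in\Z}\nu_i\otimes\iota\nu_i .
\]
The measure $\nu_i$ depends only on the visible walls within distance $C$ of $i$, in a way that commutes with integer shifts.
\end{lmm}

\begin{proof}
Let $c_3$ be a small constant. By the pigeonhole principle, $[i,i+c_3\alpha]$ has a subset of measure at least $c\alpha^2$ on which the normal to $F^0_+$ is within $c_3\alpha$ of one direction $n$. Let $Z'$ be the part of $\cL_+$ above this subset. The ray from $(i,F^0_+(i))$ in direction $n$ meets $F^0_-$ at some abscissa $x_*$. In the same way, $[x_*,x_*+c_3\alpha]$ has a subset of measure at least $c\alpha^2$ on which the normal to $F^0_-$ is within $c_3\alpha$ of one direction $n'$. Let $Z$ be the part of $\cL_-$ above it. Let $\Theta$ be the interval of length $c_3\alpha$ centred at the mirror image of $-n$ in $n'$.

Consider the paths that arrive along a ray $\phi\in\Theta$ at $z_1\in Z$, fly to $z_2\in Z'$, fly to $z_3\in Z$, and leave in a direction $\phi'\in\Theta$. If $c_3$ is small, all their chords are upright and the directions at all three collisions are matched. By Lemma~\ref{l_collision} and two changes to polar coordinates, these paths have measure at least
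\[
c\,(\delta\alpha^2)^{-3}\,d\phi\,dz_1\,dz_2\,dz_3\,d\phi' .
\]
Let $\nu_i$ be the law of $\zeta^-(z,\phi)$ when $(z,\phi)$ is uniform on $Z\times\Theta$. We have $|Z|,|Z'|\ge c\delta\alpha^3$. Integrating over $z_2$ therefore gives at least $c\alpha^5\,\nu_i\otimes\iota\nu_i$, and \eqref{lines} gives $\nu_i\le C\alpha^{-3}\lambda$. Different values of $i$ use disjoint sets of paths. The choices above can be made by a fixed measurable rule.
\end{proof}

Let $Q=\frac12(P+P^3)$. Thus we observe the stochastic billiard after one or three steps, as decided by independent fair coins. We add to $M$ a state $i$, called a \emph{station}, for each $i\in\Z$. Put $\hat\lambda=\lambda+\kappa\sum_i\delta_i$, where $\delta_i$ is the unit mass at $i$, and define a kernel $\hat Q$ on $M\cup\Z$ by
\[
\hat\lambda\hat Q=\lambda Q-\kappa\sum_i\nu_i\otimes\iota\nu_i+\kappa\sum_i\bigl(\nu_i\otimes\delta_i+\delta_i\otimes\iota\nu_i\bigr).
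\]
This measure is nonnegative, both its marginals are $\hat\lambda$, and it is reciprocal if we set $\iota i=i$. Erasing the visits to stations gives the chain $Q$. Conversely, we construct the chain $\hat Q$ on the probability space of the stochastic billiard, by inserting these visits with their conditional probabilities. We call its transitions \emph{moves}. Each move changes the position by at most $C$.

Let $\tau(\zeta)\le C$ be the mean duration of a transition of $Q$ from $\zeta$, and let $\tau=0$ at stations. The \emph{clock} is the sum of $\tau$ along the chain $\hat Q$. Its difference from the true time is, along the transitions of $Q$, a martingale with bounded increments. Let $Y_0,Y_1,\dots$ be the successive stations visited, and let $p_{ij}$ be their transition probabilities. An \emph{excursion} is the piece of the chain between two successive stations, and $m_i$ is the mean clock time of an excursion from $i$. For $h:\Z\to\mathbb R$ put
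\[
\nabla h(i)=h(i+1)-h(i),\qquad \cD(h)=\frac12\sum_{i,j}p_{ij}\bigl(h(i)-h(j)\bigr)^2 .
\]
The \emph{cell} $v\in\Z$ is the collection of visible coefficients $\xi^\pm_{n,j}$ with $j2^{-n}\in[v,v+1)$. The cells are independent and identically distributed.

\begin{lmm}\label{l_stations}
The following statements hold for all visible walls.
\begin{itemize}
\item[(i)] From a station, or from the initial law, the next station is reached after more than $t$ moves with probability at most $Ke^{-t/K}$. Moreover, $c\le m_i\le K$.
\item[(ii)] We have $p_{ij}=p_{ji}$, and $K^{-1}\|\nabla h\|_2^2\le\cD(h)\le K\|\nabla h\|_2^2$ whenever $\nabla h\in\ell^2$.
\item[(iii)] Changing cell $v$ changes $p_{ij}$ by at most $Ke^{-(|i-v|+|j-v|)/K}$, and it changes $m_i$ by at most $Ke^{-|i-v|/K}$.
\end{itemize}
\end{lmm}

\begin{proof}
For $u\in L^2(\hat\lambda)$, let $\hat\cE(u)=2\langle u,(I-\hat Q)u\rangle$. It equals the integral of $(u(\zeta')-u(\zeta))^2$ with respect to $\hat\lambda\hat Q$. Hence
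\[
\hat\cE(u)\ge\frac12\cE(u)+\kappa\sum_i\int(u-u(i))^2d\nu_i .
\]
Apply Lemma~\ref{l_poincare} with $r\ge1$ so large that $M_i(r)$ carries $\nu_i$ and $\nu_{i+1}$. Since $\nu_j\le K\lambda$, we can compare $\bar u_i$ with $u(i)$ and with $u(i+1)$. This gives
\begin{equation}\label{P2}
\sum_i\Bigl[\bigl(u(i+1)-u(i)\bigr)^2+\int_{M_i(1)}\bigl(u-u(i)\bigr)^2d\lambda\Bigr]\le K\hat\cE(u).
\end{equation}

(i) Let $Q_0$ be the kernel $\hat Q$ killed at the stations. It is a contraction of $L^2(\lambda)$. By \eqref{P2}, applied to functions that vanish at the stations, $\langle u,(I-Q_0)u\rangle\ge\|u\|^2/K$. Therefore
\[
\bigl\|\tfrac12(I+Q_0)u\bigr\|^2\le\|u\|^2-\tfrac12\langle u,(I-Q_0)u\rangle\le(1-1/K)\|u\|^2 .
\]
The lazy chain $\frac12(I+Q_0)$ survives $t$ moves with at least the probability that the chain $Q_0$ does. It stays in a set of $\lambda$-measure at most $Ct$, and it starts from a law whose density has $L^2$ norm at most $K$. So the survival probability is at most $K\sqrt t\,e^{-t/K}$. This proves the tail bound and $m_i\le K$. We have $m_i\ge c$ because every excursion contains an upright chord.

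(ii) Symmetry follows from reciprocity, and the upper bound follows from (i). For finitely supported $h$, let $u$ be the expected value of $h$ at the first station, with $u=h$ on $\Z$. Since $I-Q_0$ is invertible, $u\in L^2(\hat\lambda)$. As $(I-\hat Q)u$ vanishes on $M$, we have $\hat\cE(u)=2\kappa\cD(h)$, and \eqref{P2} gives the lower bound. It extends to all $h$ because gradients of finitely supported functions are dense in $\ell^2$.

(iii) Cell $v$ affects $\hat Q$ and $\tau$ only within distance $C$ of $v$. An excursion from $i$ to $j$ that visits this region has at least $c(|i-v|+|j-v|)-C$ moves. Now use (i).
\end{proof}

\subsection{Resistances and exit times}

We use standard facts about electrical networks \cite[Chapters 2 and 9]{LP}. By Lemma~\ref{l_stations}(ii), the walk $Y$ is irreducible and recurrent, and $\cD$ is a Hilbert norm on functions with $\nabla h\in\ell^2$, modulo constants. For $a,b\in\Z$, let $V_{ab}$ be the potential of the unit current from $a$ to $b$. It is defined by $\cD(V_{ab},h)=h(a)-h(b)$ for all $h$. Let $\cR(a,b)=\cD(V_{ab})$ be the effective resistance. Then $|a-b|/K\le\cR(a,b)\le K|a-b|$, the function $V_{ab}$ takes its values between $V_{ab}(b)$ and $V_{ab}(a)$, and
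\begin{equation}\label{potential}
V_{ab}(i)-V_{ab}(j)=\cD(V_{ab},V_{ij})=\tfrac12\bigl[\cR(a,j)+\cR(b,i)-\cR(a,i)-\cR(b,j)\bigr].
\end{equation}
The middle term is symmetric in the two pairs. Hence $|\nabla V_{ab}(i)|\le\cR(i,i+1)\le K$. For $a<b$, let $\cC(a,b)$ be the effective conductance between $(-\infty,a]$ and $[b,\infty)$.

\begin{lmm}\label{l_resist}
For $a<b$ and all visible walls,
\begin{equation}\label{conduct}
\frac1{\cR(a,b)}\le\cC(a,b)\le\frac{\cR(a,b)+K}{\cR(a,b)^2}.
\end{equation}
There is a nonrandom $\rho\in[1/K,K]$ such that, for all $L\ge1$,
\[
|\EE\cR(0,L)-\rho L|\le K\sqrt L,\qquad \operatorname{Var}\cR(0,L)\le KL,\qquad \operatorname{Var}\sum_{i=1}^Lm_i\le KL .
\]
\end{lmm}

\begin{proof}
Write $V_{ab}-V_{ab}(b)=h_-+h_+$, where $h_-$ is supported to the left of $b$ and $h_+$ to its right. Then $\cD(V_{ab},h_+)=0$. Since $V_{ab}$ is $K$-Lipschitz,
\[
\cD(h_+)=-\cD(h_-,h_+)=\sum_{i<b<j}p_{ij}h_-(i)h_+(j)\le K .
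\]
The same holds for the part of $V_{ab}-V_{ab}(a)$ to the left of $a$. Subtract these two parts from $V_{ab}$. The result is constant on each half-line, and its energy is at most $\cR(a,b)+K$. The Dirichlet principle now gives the upper bound in \eqref{conduct}. The lower bound is Rayleigh's monotonicity principle.

For $a<b<b'$ we have $V_{ab'}=V_{ab}+V_{bb'}$, so that
\[
\cR(a,b)+\cR(b,b')-\cR(a,b')=2h_+(b')\in\bigl[0,K\sqrt{b'-b}\,\bigr].
\]
Thus $\EE\cR(0,L)$ is subadditive, and $\rho=\lim\EE\cR(0,L)/L$ exists. Comparing the lengths $2^nL$ and $2^{n+1}L$ and summing over $n$ gives the first estimate.

Now resample cell $v$, and mark the new quantities with a prime. With $V=V_{0L}$, we have $\cR-\cR'=\cD'(V,V')-\cD(V,V')$. By Lemma~\ref{l_stations}(iii) and the Lipschitz bound for $V'$,
\[
|\cR-\cR'|\le K\sum_ie^{-|i-v|/K}|\nabla V(i)| .
\]
The sum over $v$ of the squares of these bounds is at most $K\|\nabla V\|_2^2\le KL$. The Efron--Stein inequality gives the second estimate, and the third follows in the same way.
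\end{proof}

Put
\[
\bar m=\EE m_0,\qquad \sigma_k^2=\frac2{\rho\bar m}\in[1/K,K].
\]
Let $\cG_L$ be the event that, for all $a<b$ in $[-L^{1.1},L^{1.1}]$ with $b-a\le4L$,
\begin{equation}\label{good}
|\cR(a,b)-\rho(b-a)|+\Bigl|\sum_{a\le i\le b}m_i-\bar m(b-a)\Bigr|\le KL^{0.9}.
\end{equation}
The left side is $K$-Lipschitz in $a$ and $b$. So it suffices to check $O(L^{0.3})$ pairs on a grid of mesh $L^{0.9}$. By Lemma~\ref{l_resist} and Chebyshev's inequality,
\begin{equation}\label{goodprob}
\PP[\cG_L]\ge1-KL^{-1/2}.
\end{equation}

\begin{lmm}\label{l_exit}
Start from a station $i$, and let $L\ge2$ be an integer. Let $n_*$ be the first $n$ with $|Y_n-i|\ge L$, and let $\mathcal A$ be the clock time elapsed until then. For all visible walls, the mean number of moves is at most $KL^2$, and $\tE^k\mathcal A^2\le KL^4$. On $\cG_L$, if $|i|\le L^{1.1}-2L$, then
\[
\tP^k[Y_{n_*}>i]=\frac12+O(KL^{-0.1}),\qquad \tE^k\mathcal A=\frac{L^2}{\sigma_k^2}+O(KL^{1.9}).
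\]
\end{lmm}

\begin{proof}
Let $G(i',j)$ be the Green function of $Y$ killed on leaving $(i-L,i+L)$. Then $G(i',j)\le\cR(j,i+L)\le KL$. So the mean of $n_*$ is at most $KL^2$ from any starting station in the interval. By Lemma~\ref{l_stations}(i) and the Markov property, this gives the first two bounds. It also shows that the overshoot of $Y_{n_*}$ beyond $i\pm L$ has mean at most $K\log L$.

Put $a=i-2L$ and $b=i+2L$. By \eqref{potential} and \eqref{good},
\[
V_{ab}(i)-V_{ab}(j)=\rho(j-i)+O(KL^{0.9}),\qquad a\le j\le b .
\]
The function $V_{ab}$ is bounded, Lipschitz and harmonic in $(a,b)$. Optional stopping gives the exit probability.

In the same way, for $|j-i|<L$ and $|j'-i|\le L$,
\[
V_{jb}(j')-V_{jb}(b)=\rho\bigl(b-\max(j,j')\bigr)+O(KL^{0.9}).
\]
Since $(I-p)V_{jb}=\delta_j-\delta_b$, we obtain
\[
G(i,j)=V_{jb}(i)-\tE^kV_{jb}(Y_{n_*})=\frac\rho2\bigl(L-|i-j|\bigr)+O(KL^{0.9}).
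\]
Finally, $\tE^k\mathcal A=\sum_jG(i,j)m_j$. By \eqref{good} and summation by parts, this equals $\frac12\rho\bar mL^2+O(KL^{1.9})$.
\end{proof}

\section{Proofs of the main results}\label{s_proofs}

We use the stochastic billiard of level $k$ on the time scales $s$ such that
\begin{equation}\label{window}
s^{10}\le2^k\le s^{11}.
\end{equation}
Then $\alpha^{-1}\le s^{11\beta}$. Only finitely many quantities $K$ occur in the proof, and their exponents are absolute. We can therefore choose an absolute $\beta_0$ such that, for $\beta\le\beta_0$ and large $s$,
\begin{equation}\label{beta}
K\le s^{10^{-4}}.
\end{equation}

\subsection{Brownian approximation at one level}

\begin{prop}\label{p_BM}
Assume \eqref{window}, with $s$ large, and put $L=\lfloor s^{0.49}\rfloor$. On $\cG_L$, the stochastic billiard of level $k$ can be coupled with a standard Brownian motion $B$ so that
\[
\sup_{t\le s}|X_t-\sigma_kB_t|\le s^{0.499}
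\]
with probability at least $1-s^{-0.001}$.
\end{prop}

\begin{proof}
Let $x_0=Y_0$, and let $x_{l+1}$ be the first station visited after $x_l$ at distance at least $L$ from it. Let $t_l$ be the true time of the visit to $x_l$, and let $A_l$ be the clock time. We consider $l\le N$, where $N=\lceil2\sigma_k^2s/L^2\rceil\le Ks^{0.02}$. Each of the following statements fails with probability at most $Ks^{-0.01}$.

By Lemma~\ref{l_exit} and Markov's inequality, $x_N$ is reached within $s^{1.1}$ moves. By Lemma~\ref{l_stations}(i), no excursion up to then has more than $s^{0.01}$ moves, and neither does the initial piece. Hence $|x_{l+1}-x_l|=L+O(s^{0.01})$. In particular, all $x_l$ satisfy $|x_l|\le Ks^{0.51}$, and so they lie in the range covered by Lemma~\ref{l_exit}. Moreover, $|X_t-x_l|\le2L$ for $t\in[t_l,t_{l+1}]$, and $|X_t|\le L$ for $t\le t_0$. By Doob's inequality, $|t_l-A_l|\le s^{0.9}$ for all $l\le N$.

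Given the past, the sign of $x_{l+1}-x_l$ has bias $O(KL^{-0.1})$. Since $NKL^{-0.1}\le Ks^{-0.029}$, all $N$ signs can be coupled with independent fair signs. By Skorokhod embedding, there are a Brownian motion $B$ and times $S_l$ such that
\[
x_l=\sigma_kB_{S_l}+O(Ks^{0.03}).
\]
The increments of $S_l$ are independent, with mean $L^2/\sigma_k^2$ and variance at most $KL^4$.

The increments of $A_l$ have conditional mean $L^2/\sigma_k^2+O(KL^{1.9})$ and conditional variance at most $KL^4$. We have $NKL^{1.9}\le Ks^{0.951}$ and $NKL^4\le Ks^{1.98}$. By Doob's inequality, both $A_l$ and $S_l$ stay within $s^{0.995}$ of $lL^2/\sigma_k^2$. Consequently $t_N>s$, and $|t-S_l|\le Cs^{0.995}$ for $t\in[t_l,t_{l+1}]$.

Finally, the oscillation of $\sigma_kB$ over subintervals of $[0,3s]$ of length $Cs^{0.995}$ is at most $s^{0.498}$. Together with \eqref{beta}, these bounds prove the proposition.
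\end{proof}

\subsection{Proof of Theorem~\ref{t_ip}}\label{s_proof_ip}

Let $s=s_k=2^{k/10}$. Then \eqref{window} holds for both levels $k$ and $k+1$. By (F2), the path up to time $s$ is determined by its first $Cs$ steps. For this number of steps, the bound in Proposition~\ref{p_coupling} is at most $Cs^{-5}$.

We first show that $\sigma_k$ converges. Put $\eta=Cs^{-0.001}$. By Propositions~\ref{p_coupling} and~\ref{p_BM} and by \eqref{goodprob}, the law of $s^{-1/2}X_s$ for the deterministic billiard, averaged over $\omega$, is within L\'evy--Prokhorov distance $\eta$ of the law of $\sigma_kB_1$. It is also within distance $\eta$ of the law of $\sigma_{k+1}B_1$. Hence
\[
\operatorname{Prob}[\sigma_{k+1}B_1>\sigma_k-2\eta]\ge\operatorname{Prob}[B_1>1]-2\eta ,
\]
which gives $(\sigma_k-2\eta)/\sigma_{k+1}\le1+C\eta$. The same holds with $k$ and $k+1$ exchanged. Since $\sigma_k,\sigma_{k+1}\ge1/K$, we obtain from \eqref{beta} that
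\[
|\log\sigma_{k+1}-\log\sigma_k|\le K\eta\le Cs_k^{-0.0009}.
\]
The right side decays geometrically in $k$. Therefore
\[
\sigma_k\longrightarrow\sigma\in(0,\infty).
\]
The numbers $\sigma_k$ do not depend on the initial law, so neither does $\sigma$.

Let $X^{(s)}=(s^{-1/2}X_{st})_{t\in[0,1]}$, and let $\Psi:C[0,1]\to[0,1]$ be Lipschitz. Using the second term in Proposition~\ref{p_coupling}, together with Proposition~\ref{p_BM} and \eqref{goodprob}, we get
\[
\EE\bigl|\tE_\omega\Psi(X^{(s_k)})-\operatorname{E}\Psi(\sigma_kB)\bigr|\le C_\Psi\,s_k^{-0.001}.
\]
This is summable in $k$. Take a countable convergence-determining family of functions $\Psi$. We conclude that, for almost every $\omega$, the process $X^{(s_k)}$ converges in law to $\sigma B$ under $\tP_\omega$. The ratios $s_{k+1}/s_k$ are bounded and Brownian motion is scale invariant. So the convergence holds as $s\to\infty$ along all reals, and on every bounded time interval.

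So far the law of the initial chord was fixed. Choose a countable family of bounded densities with bounded support that is dense among the probability densities in $L^1(\lambda)$. For almost every $\omega$, the convergence holds for all of them. By approximation in total variation, it then holds for every absolutely continuous law on $M$. Finally, suppose that the initial position and direction have an absolutely continuous law. Then the first complete chord has an absolutely continuous law, and it is reached in bounded time. This concludes the proof. \qed

\subsection{Proof of Theorem~\ref{t_fick}}

Let $L$ be a large integer. A \emph{passage} is a piece of path that goes from $x=0$ to $x=L$ inside the region $0<x<L$. By invariance of the Liouville measure,
\[
2\pi\cJ_L=\lambda\{\zeta_0:\text{a passage begins during step }0\}.
\]
Only chords in $M_0(C)$ contribute. Choose $k$ with $L^{30}\le2^k<2L^{30}$, so that \eqref{window} holds with $s=L^3$. Define $\cJ^k_L$ by the same formula for the stochastic billiard, integrating the probability of the event against $\lambda$.

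By Lemmas~\ref{l_stations}(i) and~\ref{l_exit} and the Markov property, the stochastic billiard stays in $[-C,L+C]$ for $L^3$ steps with probability $O(L^{-20})$. Apply Proposition~\ref{p_coupling}, with $N=L^3$ and the uniform law on $M_0(C)$, to this event and to the event that the passage is completed within $N$ steps. We obtain
\begin{equation}\label{fick1}
\EE|\cJ_L-\cJ^k_L|\le CL^{-5}.
\end{equation}

We now compute $\cJ^k_L$. The chain $\hat Q$ is recurrent, and station $0$ has mass $\kappa$. A transition of $Q$ consists on average of two steps. By the ratio ergodic theorem, the long-run number of passages per visit to station $0$ is $4\pi\cJ^k_L/\kappa$. The long-run number of crossings of $Y$ from $(-\infty,a]$ to $[b,\infty)$ per visit to station $0$ is $\cC(a,b)$.

Let $u=\lfloor\sqrt L\rfloor$. Each crossing of $Y$ over $[-u,L+u]$ contains a passage. Conversely, consider the passages that begin and end during excursions of diameter less than $u/2$. They produce distinct crossings of $Y$ over $[u,L-u]$. The number of the other passages is bounded by twice the number of steps in longer excursions that meet $[0,L]$. By Lemma~\ref{l_stations}(i), this number is $O(L^{-10})$ per visit to station $0$. Hence
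\[
\cC(-u,L+u)\le\frac{4\pi\cJ^k_L}\kappa\le\cC(u,L-u)+O(L^{-10}).
\]
By \eqref{conduct} and \eqref{good}, on $\cG_L$ we have
\begin{equation}\label{fick2}
L\cJ^k_L=\frac\kappa{4\pi\rho}\bigl(1+O(KL^{-0.1})\bigr).
\end{equation}

It remains to identify $\kappa$. The measure $\lambda$ is $\kappa$ times the sum over $i$ of the occupation measures of the excursions from $i$. By stationarity of the walls, $\kappa\bar m$ is therefore the mean of $\int\tau\,d\lambda$ per unit length of tube. For fixed walls, the flow is a suspension over $(M,\lambda)$. So the integral of the duration of one step is the Liouville volume, whose mean per unit length is $2\pi\bar w$. As a transition of $Q$ has two steps on average,
\[
\kappa\bar m=4\pi\bar w,\qquad\text{and so}\qquad \frac\kappa{4\pi\rho}=\frac{\bar w}{\rho\bar m}=\bar w\,\frac{\sigma_k^2}2 .
\]
By \eqref{goodprob}, \eqref{fick1}, \eqref{fick2} and the Borel--Cantelli lemma, $L\cJ_L\to\bar w\sigma^2/2$ almost surely along $L=\lfloor q^n\rfloor$, for every rational $q>1$. Since $\cJ_L$ is nonincreasing in $L$, letting $q\downarrow1$ concludes the proof. \qed

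\section*{Appendix}

We check Condition G for the tube \eqref{cosine}. Let $\theta_0<\min(w/3,(a-w)/2)$ and $T_0=2$. Suppose that $y$ is $\theta_0$-gliding on an interval of length $2$. By periodicity, we may assume that this interval contains $[-1/4,3/4]$.

If $y$ had no breakpoint of type $+$ in $[-1/4,1/4]$, it would be convex there. Then
\[
a-\theta_0\le y(0)\le\max\bigl(y(-1/4),y(1/4)\bigr)\le w+\theta_0,
\]
which is impossible. In the same way, $y$ has a breakpoint of type $-$ in $[1/4,3/4]$. So there are two consecutive breakpoints $x_0<x_1$ in $[-1/4,3/4]$, of types $+$ and $-$ respectively.

Let $m$ be the slope of $y$ between them. On $[-1/4,3/4]$ the function $f_-'$ first decreases and then increases. Hence, on $[x_0,x_1]$,
\[
f'_-\le\max\bigl(f'_-(x_0),f'_-(x_1)\bigr)\le m+\theta_0 .
\]
Thus $y-f_-$ decreases by at most $\theta_0$ between $x_0$ and $x_1$. But it goes from at least $w-\theta_0$ to at most $\theta_0$. This contradicts $\theta_0<w/3$.

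\end{document}
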